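\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\SSS}{\mathbb{S}}
\newcommand{\EEE}{\mathbb{E}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}
\title[Efimov's theorem in $\SSS^3$]
{Efimov's theorem in the 3-sphere via the normal Gauss map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3$-sphere contains no complete $C^2$ immersed surface whose Gauss curvature $K$ is bounded above by a negative constant. Nothing is assumed about the derivatives of $K$ or about the principal curvatures. We also exclude the weaker bound $K\le -c/(1+r)$, where $r$ is the intrinsic distance from a point, and we show that a complete surface satisfying this bound outside a compact set has finite total curvature. The proof studies the image of the normal Gauss map, which is obtained by left translation of the unit normal in $SU(2)$.
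\end{abstract}

\maketitle

\section*{Introduction}

One of the basic questions of global surface theory is which complete metrics of negative curvature can be realized in a three-dimensional space form. For Euclidean space $\EEE^3$, Hilbert \cite{Hilbert} excluded constant curvature. Some sixty years later Efimov removed the assumption of constancy:

\begin{theorem}[\cite{Efimov64}, see also \cite{Klotz}]
No complete surface with $K\le-\varepsilon<0$ is $C^2$ immersed in $\EEE^3$.
\end{theorem}

Hilbert's theorem remains true in the unit sphere $\SSS^3$ \cite{Spivak}, while complete flat surfaces exist there in abundance \cite{Kitagawa, Weiner, EKU}. It is therefore natural to ask whether a complete surface in $\SSS^3$ can have $K\le-\varepsilon$. To our knowledge this has been answered only under additional hypotheses. Schlenker \cite{Schlenker} excluded such surfaces when they are smooth and satisfy a bound on the gradient of the curvature. G\'alvez, Mart\'{\i}nez and Teruel \cite{GMT} treated surfaces in space forms for which a principal curvature stays away from zero.

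Efimov's argument takes place on the Gauss image, so a proof in $\SSS^3$ along his lines needs a suitable Gauss map. Brander, Inoguchi and Kobayashi \cite{BIK} singled out the \emph{normal Gauss map} $\nu=f^{-1}n$ of a surface $f$ in $\SSS^3=SU(2)$ with unit normal $n$. They showed, for $K<1$, that $\nu$ is Lorentz harmonic with respect to the second fundamental form exactly when $K$ is constant. Behind this lies a pointwise relation between $\dd\nu$ and $f^{-1}\dd f$ in the two asymptotic directions. The relation holds for variable $K$ as well, and it contains no derivative of $K$.

We use this relation to answer the question without additional hypotheses, and we allow the curvature to decay. Let $r$ be the intrinsic distance from a point of a complete $C^2$ surface in $\SSS^3$, and consider the inequality
\begin{equation}\label{hyp}
K\le-\frac{c}{1+r},\qquad c>0 .
\end{equation}
We prove that (\ref{hyp}) cannot hold on the whole surface (Theorem \ref{thmA}). If it holds outside a compact set, then $\int|K|\,\dd A<\infty$ (Theorem \ref{thmB}).

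\subsection{Outline of this article}
Sections \ref{sec:prelim} and \ref{sec:surf} fix the conventions and collect the formulas for the normal Gauss map. Section \ref{sec:max} contains the main estimate. It concerns a piece of surface whose Gauss image is a thin strip with one concave side, and it says that the whole piece lies near its other three sides. In Section \ref{sec:image} we deduce that the Gauss image is convex and prove the two theorems. The last section treats the Euclidean limit and gives examples.

\subsection{Examples}
Some restriction on the decay of $K$ is necessary. For every $m>2$ there is a complete plane in $\SSS^3$ with $K\le-c(1+r)^{-m}$ (Example \ref{ex:decay}). We do not decide what happens for $1<m\le2$. There are also complete surfaces with $K\le-1/2$ outside a compact set (Example \ref{ex:cusp}), so Theorem \ref{thmB} is not vacuous.

\subsection{Comparison with other methods}
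The general plan, which is to exclude concave boundary points of the Gauss image and then to conclude that the image is convex, is Efimov's. The integral curves in Lemma \ref{lem:step} are analogues of the chains in his proof \cite{Efimov64, Klotz}. In \cite{Efimov68} he also treated plane maps whose differential has a skew part, as $\dd\nu$ does, and curvatures that are allowed to decay. Those results rely on position coordinates in a plane. Their substitutes here are the components of $f^{-1}\dd f$, which are not closed. We handle this with a length estimate for pairs of non-closed $1$-forms (Lemma \ref{lem:taut}) and a dyadic iteration.

Schlenker works with the third fundamental form, which has variable curvature in $\SSS^3$. The metric induced by $\nu$ always has curvature $1$, and this is why we never differentiate $K$. For $K\le-\varepsilon$, the Euclidean counterpart of Theorem \ref{thmB} is proved in \cite{GMT}. Left and right translates of the normal were used for flat tori in \cite{Weiner}. From \cite{BIK} we take the normal Gauss map and its structure equations for $K<1$. The loop group of that paper is not available when $K$ varies, and we do not use it.

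\section{Preliminaries}\label{sec:prelim}

\subsection{The group $\SSS^3$}
We regard $\SSS^3=SU(2)$ as the group of unit quaternions. Its Lie algebra is the space $\real^3$ of imaginary quaternions, where
\[
XY=-\langle X,Y\rangle+X\times Y .
\]
Left translations are isometries. The unit sphere of $\real^3$ is denoted by $\SSS^2$.

\subsection{Conventions}
Throughout, $M$ is a connected smooth surface without boundary, and $f:M\to\SSS^3$ is a $C^2$ immersion whose induced metric is complete. Closed bounded subsets of $M$ are then compact. We write $S$ for the shape operator, $K=1+\det S$ for the Gauss curvature, and $\dd A$ for the area element.

Distances do not decrease on passing to a covering, so (\ref{hyp}) is inherited by the orientable double cover. We therefore assume that $M$ is oriented, and we let $J$ be the rotation by $\pi/2$ in $TM$. We may also assume that $c\le1$.

\section{Surface theory in $\SSS^3$}\label{sec:surf}

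\subsection{The normal Gauss map}
Put $\omega=f^{-1}\dd f$ and $\nu=f^{-1}n$. Both are of class $C^1$. At each point, $\omega$ is an isometry of the tangent plane of $M$ onto $\nu^\perp$. We choose the sign of $n$ so that $\omega\circ J=\nu\times\omega$. The Maurer--Cartan equation $\dd\omega=-\omega\wedge\omega$ then reads
\begin{equation}\label{MC}
\dd\omega=-2\nu\,\dd A .
\end{equation}
Since $\dd n=-\dd f\circ S$ and $\omega\nu=\omega\times\nu$, we have
\begin{equation}\label{dnu}
\dd\nu=-\omega\nu-\omega\circ S=\omega\circ(J-S).
\end{equation}
As $S$ is symmetric, $\det(J-S)=1+\det S=K$. Thus the Jacobian of $\nu:M\to\SSS^2$ is the intrinsic curvature. In particular, $\nu$ is a local $C^1$ diffeomorphism wherever $K<0$.

\subsection{Asymptotic directions}
Suppose that $K<0$ at a point, and write $K=1-\rho^2$ with $\rho>1$. The endomorphism $JS$ has trace $0$ and determinant $-\rho^2$. It has eigenvectors $X_\pm$ with eigenvalues $\pm\rho$, and these span the two asymptotic directions. By (\ref{dnu}), $\nu\times\dd\nu=-\omega\circ(\mathrm{id}+JS)$, so
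\begin{equation}\label{asym}
(\nu\times\dd\nu)(X_\pm)=-(1\pm\rho)\,\omega(X_\pm).
\end{equation}

\begin{remark}
The factors $\rho\pm1$ are those in the Maurer--Cartan form of the coordinate frame of \cite[Section 3.1]{BIK}. When $K$ is constant, their quotient is the value of the loop parameter from which the surface is recovered there.
\end{remark}

\subsection{Central projection}
Let $e_1,e_2,e_3$ be any positive orthonormal basis of $\real^3$. On the open hemisphere centred at $e_3$ we use the coordinates $(p,q)$ defined by
\[
\nu=\frac{pe_1+qe_2+e_3}{W},\qquad W=\sqrt{1+p^2+q^2}.
\]
Great circles are straight lines in these coordinates. Spherical lengths and areas are at most the Euclidean ones.

Put $\omega_i=\langle\omega,e_i\rangle$. Since $\omega_3=-p\omega_1-q\omega_2$, every tangent vector $X$ of $M$ satisfies
\begin{equation}\label{coframe}
|X|\le W\,\bigl(|\omega_1(X)|+|\omega_2(X)|\bigr).
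\end{equation}
For real $t$, a direct computation gives
\begin{equation}\label{time}
\langle\nu\times\dd\nu,\,e_1+te_2\rangle=-W^{-2}(\dd q-t\,\dd p).
\end{equation}

\begin{lemma}\label{lem:field}
Let $D\subset M$ be a compact set which $\nu$ maps into the hemisphere, and suppose that $K\le-k$ on $D$, where $0<k\le1$. For each $t\in\real$ there is a continuous vector field $X$ near $D$ such that
\[
(\dd q-t\,\dd p)(X)=1,\qquad |(\omega_1+t\omega_2)(X)|<3/k .
\]
\end{lemma}

\begin{proof}
At a point of $D$ the form $\dd q-t\,\dd p$ is not zero, so it takes the value $1$ on some asymptotic vector $X$. By (\ref{asym}) and (\ref{time}),
\[
|(\omega_1+t\omega_2)(X)|\le\frac1{\rho-1}\le\frac{\sqrt{1+k}+1}{k}<\frac3k .
\]
Extend $X$ to a continuous local field satisfying the required equation. The strict inequality persists nearby. Both conditions are convex in $X$, so the local fields can be combined by a partition of unity.
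\end{proof}

\section{A maximum principle for the distance}\label{sec:max}

\subsection{Pairs of $1$-forms}
Lemma \ref{lem:field} produces curves along which one component of $\omega$ is small. The other component may be very large on the same curve. The next lemma combines two such curves into a single short one. By a \emph{rectangle} in $M$ we mean the image of a closed Euclidean rectangle under a $C^1$ embedding of a neighbourhood of it.

\begin{lemma}\label{lem:taut}
Let $D$ be a rectangle, and let $\alpha_1,\alpha_2$ be $C^1$ $1$-forms near $D$ that are linearly independent at each point. Let $\gamma_1,\gamma_2$ be piecewise $C^1$ paths in $D$ from $P$ to $Q$. Then
\[
\inf_\gamma\int_\gamma\bigl(|\alpha_1|+|\alpha_2|\bigr)
\le\sum_{i=1}^2\Bigl(\int_{\gamma_i}|\alpha_i|+\int_D|\dd\alpha_i|\Bigr),
\]
where $\gamma$ runs over the Lipschitz paths in $D$ from $P$ to $Q$.
\end{lemma}

\begin{proof}
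Both sides vary continuously under $C^1$ perturbations of the forms. We may therefore assume that the forms are smooth and independent on an open disc $U\supset D$.

We first write $\alpha_i=g_i\,\dd x_i$ near $D$, with $x_i$ smooth and $g_i>0$. This is a theorem of Kamke (see \cite{HR}), and we recall the argument. By the Poincar\'e--Bendixson theorem, each leaf $L$ of $\ker\alpha_i$ is a properly embedded line in $U$. It divides $U$ into a positive and a negative side. Choose a compact arc of $L$ containing $L\cap D$ in its interior. Around this arc choose a thin flow box whose two transverse ends miss $D$ and which meets $L$ only in the arc. On the box, take a nondecreasing function of the transverse coordinate which equals $\pm1$ near the two long sides and has positive derivative on $L$. Extend it by $\pm1$ on the two sides of $L$. The result is smooth near $D$. Its differential is a nonnegative multiple of $\alpha_i$, and the multiple is positive near $L\cap D$. A finite sum of such functions gives $x_i$.

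The map $F=(x_1,x_2)$ is a local diffeomorphism. Let $\gamma$ be a shortest path in $D$ from $P$ to $Q$ for the flat metric $\dd x_1^2+\dd x_2^2$, parametrized by arc length.

Fix $i$. For almost every $s$ the following two statements hold. The set $\{x_i=s\}\cap D$ is a finite union of disjoint arcs, each of which cuts $D$ into two parts; closed curves do not occur, because the other coordinate is strictly monotone along a leaf. The function $x_i\circ\gamma$ takes the value $s$ only finitely often, at interior parameter values where it has a nonzero derivative.

Let $\Lambda$ be one of these arcs. Then $F$ maps $\Lambda$ bijectively onto a straight segment. If $\gamma$ met $\Lambda$ twice, the intervening part of $\gamma$ would be no longer than the corresponding part of $\Lambda$. Its image under $F$ would then be a straight segment, and $x_i$ would be constant on it. This is excluded by the choice of $s$. Hence $\gamma$ meets $\Lambda$ at most once, and if it does, it passes from one side to the other. In that case $\Lambda$ separates $P$ from $Q$, so $\gamma_i$ also meets $\Lambda$. Two values of $g_i$ on $\Lambda$ differ by at most $\int_\Lambda|\dd g_i|$. Summing over the arcs, we obtain
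\[
\sum_{\gamma\cap\{x_i=s\}}g_i\ \le\ \sum_{\gamma_i\cap\{x_i=s\}}g_i\ +\int_{\{x_i=s\}\cap D}|\dd g_i| .
\]
Integrate with respect to $s$. By the coarea formula,
\[
\int_\gamma|\alpha_i|\le\int_{\gamma_i}|\alpha_i|+\int_D|\dd g_i\wedge\dd x_i| .
\]
Since $\dd g_i\wedge\dd x_i=\dd\alpha_i$, and the same path $\gamma$ serves for both values of $i$, the lemma follows.
\end{proof}

\subsection{Strips with a concave side}
Fix a central projection and numbers $b>0$ and $0<\kappa\le1$. Put $\psi=q+\kappa p^2$. For $0\le a<a'\le1$ define
\[
D(a,a')=\{|p|\le b,\ a\le\psi\le a'\}\subset\SSS^2 .
\]
This is a rectangle in the coordinates $(p,\psi)$, and it is concave along its bottom side $\psi=a$. Let $\Gamma(a,a')$ be the union of the other three sides.

\begin{definition}
A \emph{lift} of a set $Y\subset\SSS^2$ is a continuous map $\sigma:Y\to\{K<0\}\subset M$ with $\nu\circ\sigma=\mathrm{id}$.
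\end{definition}

Two lifts of a connected set coincide if they agree at one point. A lift of a compact arc, triangle or rectangle extends to a neighbourhood, where it is a $C^1$ embedding. When a lift is fixed, we identify $Y$ with $\sigma(Y)$. In the rest of this section, $C$ denotes constants that depend only on $b$ and $\kappa$.

\begin{lemma}\label{lem:step}
Suppose that $D=D(a,a+h)$ has a lift on which $K\le-k$, where $0<k\le1$, and put $\Gamma=\Gamma(a,a+h)$. Then every $P\in D$ with $\psi(P)\ge a+h/2$ satisfies
\[
r(P)\le\max_\Gamma r+Ck^{-1}h^{1/4}.
\]
\end{lemma}

\begin{proof}
The Jacobian of $\nu$ is $K$, so the area of $D$ in $M$ satisfies
\begin{equation}\label{area}
\Area(D)\le 2bh/k .
\end{equation}

We begin by finding a short curve that cuts $P$ off from $\Gamma$. Choose a smooth function $\tilde r$ near $D$ with $|\tilde r-r|\le h^{1/4}$ and $|\dd\tilde r|\le2$, and put $s_0=\max_\Gamma\tilde r$. By (\ref{area}), the coarea formula and Sard's theorem, there is a value $s\in(s_0,s_0+h^{1/4})$, regular for $\tilde r$ and for its restriction to the bottom side, such that
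\begin{equation}\label{cut}
\operatorname{length}\bigl(\{\tilde r=s\}\cap D\bigr)\le Ck^{-1}h^{3/4}.
\end{equation}
On the set $\{\tilde r\le s\}$ we have $r\le\max_\Gamma r+3h^{1/4}$. So we may assume that $\tilde r(P)>s$. The level set in (\ref{cut}) is a finite disjoint union of circles and of arcs ending on the bottom side. It separates $P$ from the connected set $\Gamma$. Since $D$ is a disc, one of its components, $\Lambda$ say, already does so.

Next we construct two paths from $P$ to $\Lambda$. Put
\[
t_\pm=-2\kappa\,p(P)\pm\sqrt{\kappa h},\qquad
\zeta_\pm=q-t_\pm p,\qquad
\alpha_\pm=\omega_1+t_\pm\omega_2 .
\]
Write $\Delta$ for the increment of a function from its value at $P$. Then
\begin{equation}\label{barrier}
\Delta\psi=\Delta\zeta_\pm+\kappa(\Delta p)^2\pm\sqrt{\kappa h}\,\Delta p
\ \ge\ \Delta\zeta_\pm-h/4 .
\end{equation}
Take the field given by Lemma \ref{lem:field} for $t=t_\pm$, and follow an integral curve from $P$. Such a curve exists by Peano's theorem, and the elapsed time equals $\Delta\zeta_\pm$. By (\ref{barrier}), as long as the curve stays in $D$ it satisfies $\psi\ge a+h/4$, and the elapsed time is at most $3h/4$. The curve therefore reaches $\Gamma$, and before that it meets $\Lambda$ at a point $Q_\pm$. The integral of $|\alpha_\pm|$ along it from $P$ to $Q_\pm$ is at most $3h/k$.

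Let $\gamma_+$ be the first of these curves, ending at $Q_+$. Let $\gamma_-$ be the second, continued along $\Lambda$ from $Q_-$ to $Q_+$. Since $|t_\pm|\le2b+1$, formulas (\ref{cut}), (\ref{MC}) and (\ref{area}) give
\[
\int_{\gamma_\pm}|\alpha_\pm|\le Ck^{-1}h^{3/4},\qquad
\int_D|\dd\alpha_\pm|\le Ck^{-1}h .
\]
We have $\omega_2=(\alpha_+-\alpha_-)/(2\sqrt{\kappa h})$ and $\omega_1=\alpha_+-t_+\omega_2$, and $W\le C$ on $D$. So (\ref{coframe}) yields
\[
|X|\le Ch^{-1/2}\bigl(|\alpha_+(X)|+|\alpha_-(X)|\bigr).
\]
By Lemma \ref{lem:taut}, the distance from $P$ to $Q_+$ is at most $Ck^{-1}h^{1/4}$. As $\tilde r(Q_+)=s$, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:max}
There is a number $h_0>0$, depending only on $b$, $\kappa$ and $c$, with the following property. If $a'-a\le h_0$, and $D(a,a')$ has a lift on which \textup{(\ref{hyp})} holds, then
\[
1+\max_{D(a,a')}r\ \le\ 2\Bigl(1+\max_{\Gamma(a,a')}r\Bigr).
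\]
\end{proposition}

\begin{proof}
Put $h=a'-a$ and $R=\max_{D(a,a')}r$. Then $K\le-k$ on the lift, with $k=c/(1+R)$. Apply Lemma \ref{lem:step} successively to the strips $D(a,a+2^{-j}h)$, $j=0,1,2,\dots$. The top side of each strip after the first lies in the part controlled at the previous step, and its vertical sides lie in $\Gamma(a,a')$. The errors form a convergent geometric series, and the bottom side is reached by continuity. Hence
\[
R\le\max_{\Gamma(a,a')}r+Cc^{-1}(1+R)\,h^{1/4}.
\]
It suffices to choose $h_0$ with $Cc^{-1}h_0^{1/4}\le1/2$.
\end{proof}

\section{The image of the normal Gauss map}\label{sec:image}

\subsection{Lifting triangles}
We now assume that (\ref{hyp}) holds on $N=M\setminus M_0$, where $M_0$ is compact and possibly empty. All lifts in this section take values in $N$.

The \emph{Gauss length} of a path in $M$ is the length of its image under $\nu$. Let $d^*(x,y)$ be the infimum of the Gauss lengths of paths from $x$ to $y$. Put $\delta(x)=d^*(x,M_0)$, with $\delta\equiv\infty$ if $M_0$ is empty. If $M_0$ is not empty, then $\delta$ is continuous and is $1$-Lipschitz for $d^*$. It vanishes exactly on $M_0$, because $\nu$ is a local diffeomorphism on $N$.

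\begin{definition}
Two points $x,y\in N$ are \emph{joined} if $\nu(y)\ne-\nu(x)$ and the shortest arc from $\nu(x)$ to $\nu(y)$ has a lift running from $x$ to $y$.
\end{definition}

The points joined to a given point form an open set. If $x$ and $y$ are joined, then $d^*(x,y)$ is the spherical distance between $\nu(x)$ and $\nu(y)$. If in addition $\nu(x)=\nu(y)$, then $x=y$.

\begin{lemma}\label{lem:triangle}
Let $y$ be joined to $x$ and to $z$. Suppose that $\nu(x),\nu(y),\nu(z)$ lie in an open hemisphere, and that every point of the triangle $T$ which they span is at distance less than $\delta(y)$ from $\nu(y)$. Then $x$ is joined to $z$.
\end{lemma}

\begin{proof}
If $T$ is degenerate, this follows from the uniqueness of lifts. Otherwise, use central projection in the given hemisphere to define $T_\tau$, the image of $T$ under the homothety with centre $\nu(y)$ and ratio $\tau\in(0,1]$. The set of $\tau$ for which $T_\tau$ has a lift through $y$ is a nonempty initial interval, open in $(0,1]$. Let $\tau_*$ be its supremum. It is enough to lift $T_{\tau_*}$.

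Let $\beta$ be the side of $T_{\tau_*}$ opposite to $\nu(y)$. We already have a lift $\sigma$ of $T_{\tau_*}\setminus\beta$. On the other two sides it agrees with the lifts that join $y$ to $x$ and to $z$, so it extends to small discs around the two ends of $\beta$. By the hypothesis on $T$, we can choose these discs and a number $\varepsilon>0$ so that $\delta\circ\sigma\ge2\varepsilon$ throughout.

Now take central projection at the midpoint of $\beta$, with $\beta=[-b,b]\times\{0\}$ and with the triangle on the side $q>0$. For a sufficiently small positive $\eta<\min(1,\varepsilon)$, the lift $\sigma$ is defined on
\[
\{|p|\le b,\ 0<q\le\eta\}\ \cup\ \{|p|=b,\ |q|\le\eta\}.
\]
Choose $\kappa\in(0,1]$ with $\kappa b^2\le\eta/2$. Then $\sigma$ is defined on $D(\kappa b^2,\eta)$. Let $a_*$ be the infimum of those $a\in[0,\kappa b^2]$ for which this lift extends to $D(a,\eta)$. The extensions fit together to a lift $\sigma'$ of $\{|p|\le b,\ a_*<\psi\le\eta\}$, and $\sigma'$ agrees with $\sigma$ on the two vertical sides. Every point of this set is connected to the top side by a vertical segment of length at most $\eta$, so $\delta\circ\sigma'\ge\varepsilon$.

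Fix $a'\in(a_*,\eta)$ with $a'-a_*\le h_0$. As $a$ decreases to $a_*$, the lifts of $\Gamma(a,a')$ stay in one compact set. By Proposition \ref{prop:max}, $r\circ\sigma'$ is bounded. Since $M$ is complete, the image of $\sigma'$ lies in a compact set of the form $\{r\le R,\ \delta\ge\varepsilon\}\subset N$. At the points of this compact set, $\nu$ has local inverses defined on discs of a uniform radius. Restricted to small squares in the coordinates $(p,\psi)$, these inverses extend $\sigma'$ across the side $\psi=a_*$.

It follows that $a_*=0$ and that $D(0,\eta)$ has a lift. This lift agrees with $\sigma$ on the connected set $D(0,\eta)\cap\{q>0\}$. Since $\beta\subset D(0,\eta)$, it extends $\sigma$ to all of $T_{\tau_*}$.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $x\in N$.
\begin{enumerate}
\item If $\delta(x)>2\pi$, then $M_0$ is empty, and $x$ is joined to every $y\in M$ with $\nu(y)\ne-\nu(x)$.
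\item If $0<\varepsilon<\pi/8$ and $\delta(x)>4\varepsilon$, then $\nu$ maps the ball $B^*(x,\varepsilon)=\{y:d^*(x,y)<\varepsilon\}$ injectively into $\SSS^2$, and isometrically for $d^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Remove the discrete set $\nu^{-1}(-\nu(x))$ from the component of $N$ containing $x$. What remains is a connected surface $N'$. Suppose that points $y_j$ joined to $x$ converge to $z\in N'$. For large $j$, the point $y_j$ is joined to $z$, and $\nu(x),\nu(y_j),\nu(z)$ lie in an open hemisphere. Also $\delta(y_j)>\pi$. By Lemma \ref{lem:triangle}, $z$ is joined to $x$. The points joined to $x$ thus form an open and closed subset of $N'$, which must be all of $N'$. In particular $\delta\ge\pi$ on the closure of $N'$ in $M$. The component of $N$ containing $x$ is therefore closed in $M$, and so it equals $M$.

(2) The ball is connected, and $\delta>3\varepsilon$ on it. Any triangle spanned by points of its image has diameter less than $2\varepsilon$. The same open and closed argument shows that every point of the ball is joined to $x$. A further application of Lemma \ref{lem:triangle}, with $x$ as the middle point, shows that any two points of the ball are joined.
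\end{proof}

\subsection{Non-existence}
We can now prove the main result.

\begin{theorem}\label{thmA}
Let $f:M\to\SSS^3$ be a $C^2$ immersion of a connected surface with complete induced metric, and let $r$ be the distance from a point of $M$. Then there is no $c>0$ such that $K\le-c/(1+r)$ on all of $M$.
\end{theorem}

\begin{proof}
Suppose there is, and take $M_0$ to be empty. By Lemma \ref{lem:convex}(1), any two points whose images are not antipodal are joined. Hence $\nu$ is injective, and the open set $\Omega=\nu(M)$ contains the shortest arc between any two of its points that are not antipodal.

If $\Omega$ contained an antipodal pair $\pm v$, the arcs from $-v$ to the points near $v$ would show that $\Omega=\SSS^2$. Then $M$ would be a sphere. This is impossible, because $M$ carries the continuous line field spanned by $X_+$. So the cone over $\Omega$ is an open convex set not containing the origin, and there is a unit vector $e$ with $\langle\nu,e\rangle>0$ on $M$. In particular,
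\[
\int_M|K|\,\dd A=\Area(\Omega)\le2\pi .
\]

For $R\ge1$, let $\chi_R$ be the function which equals $1$ for $r\le R$, equals $2-r/R$ for $R\le r\le2R$, and vanishes for $r\ge2R$. It is Lipschitz and has compact support. By (\ref{MC}) and Stokes' theorem,
\begin{align*}
2\int_M\chi_R\,\langle\nu,e\rangle\,\dd A
&=\int_M\dd\chi_R\wedge\langle\omega,e\rangle\\
&\le\frac1R\Area\{R\le r\le2R\}
\le\frac{1+2R}{cR}\int_{\{r\ge R\}}|K|\,\dd A .
\end{align*}
The right-hand side tends to $0$ as $R\to\infty$, while the left-hand side is positive and nondecreasing in $R$. This is a contradiction.
\end{proof}

\begin{corollary}
Every complete $C^2$ immersed surface in $\SSS^3$ has $\sup K\ge0$.
\end{corollary}

\subsection{Negative curvature outside a compact set}

\begin{theorem}\label{thmB}
Let $f:M\to\SSS^3$ be a $C^2$ immersion of a connected surface with complete induced metric. If $K\le-c/(1+r)$ outside a compact set, for some $c>0$, then $\int_M|K|\,\dd A<\infty$. In particular, if $K\le-\varepsilon<0$ outside a compact set, then $M$ has finite area.
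\end{theorem}

\begin{proof}
We may assume that $M$ is not compact. By Theorem \ref{thmA} the exceptional set $M_0$ is not empty, so $\delta\le2\pi$ by Lemma \ref{lem:convex}(1). Choose $R$ with $M_0\subset\{r<R\}$, and put $E=\{r\ge R\}$ and $E_0=\{r=R\}$. Every path from $E$ to $M_0$ meets the compact set $E_0\subset N$. Hence there is $\varepsilon_1\in(0,\pi/8)$ such that $\delta>4\varepsilon_1$ on $E$.

For $j\ge1$, let $E_j$ be the set of points connected to $E_0$ by a path in $E$ of Gauss length at most $j\varepsilon_1/3$. Since $\delta\le2\pi$, we have $E_j=E$ for large $j$.

The set $E_0$ is totally bounded for $d^*$. Suppose that $E_j$ is totally bounded, and cover it by finitely many balls $B^*(x_i,\varepsilon_1/3)$ with $x_i\in E_j$. Then the balls $B^*(x_i,\varepsilon_1)$ cover $E_{j+1}$. Each of them is isometric to a subset of $\SSS^2$ by Lemma \ref{lem:convex}(2), so $E_{j+1}$ is totally bounded as well.

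By induction, $E$ is covered by finitely many open sets on which $\nu$ is injective. Each contributes at most $4\pi$ to $\int|K|\,\dd A$, and $M\setminus E$ is relatively compact.
\end{proof}

\section{Limiting cases and examples}\label{sec:examples}

\subsection{Relation to surfaces in $\EEE^3$}
For a surface in $\EEE^3$ one takes $\omega=\dd f$ and the usual Gauss map. Then (\ref{asym}) is replaced by the Beltrami--Enneper relation
\[
(\nu\times\dd\nu)(X_\pm)=\mp\sqrt{-K}\,\omega(X_\pm),
\]
and (\ref{MC}) by $\dd\omega=0$. For $K\le-\varepsilon$, the arguments up to Lemma \ref{lem:convex} apply without further change and recover Efimov's convexity of the Gauss image. The final integration in Theorem \ref{thmA} has no Euclidean counterpart, since it uses the right-hand side of (\ref{MC}).

\subsection{Surfaces asymptotic to flat surfaces and to great circles}
We write $\SSS^3\subset\mathbb{C}^2$.

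\begin{example}\label{ex:decay}
For a function $\theta(u,v)$ on $\real^2$ with values near $\pi/4$, put
\[
f(u,v)=\bigl(\cos\theta\,e^{i(u+v)},\ \sin\theta\,e^{i(u-v)}\bigr).
\]
The induced metric is
\[
\dd u^2+2\cos2\theta\,\dd u\,\dd v+\dd v^2+\dd\theta^2 .
\]
The curvature $K=1+\det S$ is a smooth function of $\theta$ and of its first and second derivatives. If $\theta$ depends on $u$ alone, or on $v$ alone, the metric is flat. So this function vanishes when $\theta_u=\theta_{uu}=\theta_{uv}=0$, and also when $\theta_v=\theta_{vv}=\theta_{uv}=0$. By Taylor's formula, near the constant $\pi/4$ we have
\[
K=G\,\theta_{uv}+O\bigl((|\theta_u|+|\theta_{uu}|)(|\theta_v|+|\theta_{vv}|)\bigr),
\]
where $G$ is a smooth function of the same variables. To first order in $\theta-\pi/4$ the metric is that of a Chebyshev net with angle $2\theta$, whose curvature is $-2\theta_{uv}/\sin2\theta$. Hence $G=-2$ at the constant $\pi/4$.

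Given $m>2$, put
\[
w(u)=\int_0^u(1+x^2)^{-m/4}\,\dd x,\qquad
\theta=\frac\pi4+\varepsilon\,w(u)w(v).
\]
The function $w$ is bounded, and $|w''|\le mw'$. For small $\varepsilon>0$ the metric is uniformly equivalent to $\dd u^2+\dd v^2$, so it is complete. Uniformly on $\real^2$,
\[
K=-\bigl(2+O(\varepsilon)\bigr)\,\varepsilon\,w'(u)w'(v).
\]
Since $w'(u)w'(v)\ge(1+u^2+v^2)^{-m/2}$, we obtain $K\le-c(1+r)^{-m}$ for some $c>0$.
\end{example}

\begin{example}\label{ex:cusp}
Put $g(s)=1/(2\cosh s)$, and let $y(s)$ satisfy
\[
y'=\frac{\sqrt{1-g^2-g'^2}}{1-g^2}.
\]
The surface of revolution
\[
f(s,v)=\bigl(\sqrt{1-g(s)^2}\,e^{iy(s)},\ g(s)\,e^{iv}\bigr),
\qquad (s,v)\in\real\times\real/2\pi\mathbb{Z},
\]
has the complete metric $\dd s^2+g^2\dd v^2$. Its curvature is $K=-1+2/\cosh^2s$, so $K\le-1/2$ outside a compact set. The two ends are cusps that wind around a great circle. The area is $\pi^2$, in agreement with Theorem \ref{thmB}.
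\end{example}

\end{document}
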